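\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\ad}{\mathrm{ad}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Rationally connected varieties with good reduction]{Coherent cohomology of rationally connected varieties with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}


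\maketitle

\begin{abstract}
It is an open problem whether a smooth projective separably rationally connected variety $Y$ in characteristic $p$ satisfies $H^i(Y,\OO_Y)=0$ for all $i>0$. We prove that it does when $\dim Y\leq p$ and $Y$ has a projective lift over the Witt vectors. More generally, if $\cX$ is smooth and projective over $W(k)$, of any dimension, with rationally connected generic fiber, then $H^i(\cX,\OO_{\cX})=0$ for $0<i<p$. We deduce this from an inequality, valid for all smooth projective $W(k)$-schemes, which bounds the torsion of Hodge cohomology by the filtration by dimension of supports on the integral homology of the generic fiber. The last section treats arbitrary degrees and arbitrary ramification, where we obtain a bound on the exponent of $H^i(\cX,\OO_{\cX})$ that does not depend on $\cX$.
\end{abstract}

\tableofcontents

\section*{Introduction}

This note is about the cohomology of the structure sheaf of rationally connected varieties in positive characteristic. A smooth projective rationally connected complex variety has no holomorphic forms of positive degree, and Hodge symmetry then gives $H^i(\OO)=0$ for $i>0$. In characteristic $p$, the forms still vanish on a smooth projective \emph{separably} rationally connected variety $Y$ (see \cite[IV.3.8]{Ko}), but Hodge symmetry is no longer available. Whether $H^i(Y,\OO_Y)=0$ for all $i>0$ is an open problem. Serre duality settles the degree $i=\dim Y$, and the degree $i=1$ is a theorem of Gounelas (see \cite{Go}, and also \cite{BdS}). Our aim is to solve the problem in all degrees for liftable varieties of dimension at most $p$.

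We fix a perfect field $k$ of characteristic $p>0$ and write $W=W(k)$. The main result is the following (see Theorem \ref{t2} and Corollary \ref{c2}).

\begin{thm}\label{tA}
Let $\cX$ be a smooth projective $W$-scheme whose geometric generic fiber is rationally connected. Then
$$H^i(\cX,\OO_{\cX})=0 \qquad \text{for } 0<i<p.$$
In particular, if $Y$ is a separably rationally connected $k$-variety of dimension at most $p$ which is the special fiber of a smooth projective $W$-scheme, then $H^i(Y,\OO_Y)=0$ for all $i>0$.
\end{thm}

The first assertion puts no bound on the dimension. It also makes no assumption on the special fiber, which need not be separably rationally connected (see \cite{FL} for an example). The groups $H^i(\cX,\OO_{\cX})$, $i>0$, are clearly of finite length, so the theorem is a statement about torsion. Now the Betti cohomology of a rationally connected variety can have torsion, and we need a way to show that none of it comes from the structure sheaf. For this we test classes on subvarieties of small dimension (see Definition \ref{d1}).

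\begin{df}
Let $X$ be a projective variety over an algebraically closed field of characteristic zero. We denote by $F^dH^j(X)$ the group of classes in $H^j_{et}(X,\QQ_p/\ZZ_p)$ whose restriction to every closed subscheme of dimension less than $d$ is zero.
\end{df}

Over $\CC$, this filtration is dual to the filtration of integral homology by dimension of supports. Hodge theory shows that the latter constrains the Hodge numbers $h^{a,b}=\dim H^b(X,\Omega^a)$. We prove that it constrains the torsion of the Hodge cohomology of a smooth model as well (see Theorem \ref{t1}).

\begin{thm}\label{tB}
Let $\cX$ be a smooth projective $W$-scheme with connected geometric generic fiber $X$. Put $t^{a,b}=\dim_k H^b(\cX,\Omega^a_{\cX/W})[p]$. For $1\leq d\leq j\leq p-2$ we have
$$\sum_{b=d}^{j}\left(h^{j-b,b}+t^{j-b,b+1}\right)\leq \dim_{\FF_p}F^dH^j(X)[p].$$
\end{thm}

The proof compares two facts about a class in $H^b(\cX,\Omega^a\otimes\QQ_p/\ZZ_p)$. Its image in the \'etale cohomology of $X$ is zero on every subvariety of dimension less than $b$, because the reduction of such a subvariety has no Zariski cohomology in degree $b$. On the other hand, in degrees less than $p-1$, integral $p$-adic Hodge theory shows that this image is not zero unless the class is.

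Theorem \ref{tA} follows from the case $d=j$, together with a recent theorem of Hu and Wu on the Lawson homology of complex rationally connected varieties \cite{HW1,HW2}. Their theorem implies that $F^jH^j(X)=0$ for all $j>0$, and we use it as a black box.

In large degrees, or over a ramified base, the same method gives a uniform bound on the torsion (see Theorem \ref{t3}).

\begin{thm}\label{tC}
Let $K$ be a finite totally ramified extension of $W[1/p]$, and let $\cX$ be a smooth projective $\OO_K$-scheme with rationally connected geometric generic fiber. For $i>0$, the module $H^i(\cX,\OO_{\cX})$ is killed by an explicit power of $p$ which depends only on $p$, on $i$ and on the valuation of the different of $K$.
\end{thm}

We now compare these statements with earlier work. For Witt vector cohomology modulo torsion, the vanishing is due to Esnault \cite{Es}, and to Berthelot, Esnault and R\"ulling for special fibers of regular models \cite{BER}. These results give no information on torsion. The vanishing of $H^1(\OO)$ even fails for smooth Fano varieties, as Waldron and Witaszek have recently shown \cite{WW}. For Fano varieties of dimension at most $p$ which lift to $W_2(k)$, the vanishing is a case of the Kodaira theorem of Deligne and Illusie \cite{DI}, but that argument needs the anticanonical bundle to be ample. A decomposition of the diagonal, acting as in \cite{CR}, shows that $H^i(\OO)$ is killed by the torsion order of the variety. This gives vanishing only for primes which do not divide that integer, while the condition in Theorem \ref{tA} involves nothing but the degree. The cases $i\leq 2$ of Theorem \ref{tA} can be obtained from Raynaud's study of the Picard scheme \cite{Ra}. As far as we know, the cases $i\geq 3$ are new.

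The use of supports to bound the Hodge level goes back to Grothendieck \cite{Gr}. Obstructions to coniveau modulo $p$ coming from differential forms on a reduction are due to Bloch and Esnault \cite{BE}, and to Farb, Kisin and Wolfson \cite{FKW}. These authors restrict classes to small open subsets and detect $H^0(\Omega^j)$. Theorem \ref{tB} can be seen as a counterpart at the other end of the Hodge filtration, where we restrict to small closed subsets and detect $H^j(\OO)$. The splitting of Section 1 is the argument of \cite{DI}, applied to the Hodge--Tate complex of \cite{BMS} (see also \cite{Mi}).

Our solution of the problem stated at the beginning is not complete. We say nothing about varieties which do not lift to characteristic zero, and for liftable varieties of dimension greater than $p$ we obtain vanishing only in degrees less than $p-1$. We do not know whether these restrictions are necessary.

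\section{Coherent and \'etale cohomology of smooth models}

Let $K$ be a finite totally ramified extension of $W[1/p]$, and let $\delta\in\OO_K$ generate its different. We denote by $C$ the completion of an algebraic closure of $K$, by $\fm$ the maximal ideal of $\OO_C$, and by $v$ the valuation with $v(p)=1$. A morphism of $\OO_C$-modules is an \emph{almost isomorphism} if $\fm$ kills its kernel and its cokernel.

A \emph{smooth model} is a smooth projective $\OO_K$-scheme $\cX$ such that $X:=\cX_C$ is connected. We write $\cX_k$ for its special fiber and $\fX$ for the $p$-adic completion of $\cX_{\OO_C}$. The topological space of $\fX$ is that of $\cX_{\bar k}$. We write $\Omega^a$ for the sheaves of relative differential forms on $\cX$ and on $\fX$.

We set $\Lambda=\QQ_p/\ZZ_p$. For a complex of sheaves $E$ we put $E/p^n=E\otimes^{\LL}\ZZ/p^n$ and
$$H^j(-,E\otimes\Lambda):=\varinjlim_n H^j(-,E/p^n).$$
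If $\cE$ is a vector bundle on $\cX$, there is an exact sequence
\begin{equation}\label{e1}
0\to H^b(\cX,\cE)\otimes\Lambda\to H^b(\cX,\cE\otimes\Lambda)\to H^{b+1}(\cX,\cE)_{tors}\to 0,
\end{equation}
and flat base change gives
\begin{equation}\label{e2}
H^b(\fX,\cE\otimes\Lambda)\simeq H^b(\cX,\cE\otimes\Lambda)\otimes_{\OO_K}\OO_C.
\end{equation}

\subsection{Reminders on the primitive comparison theorem}

For a proper $C$-scheme $Z$ we denote by $Z^{\ad}$ the associated adic space. We will need the following result for singular $Z$ as well as for $X$.

\begin{thm}[Scholze]\label{tS}
For every proper $C$-scheme $Z$ and every $j$, the natural morphism
$$H^j_{et}(Z,\Lambda)\otimes_{\ZZ_p}\OO_C\longrightarrow H^j_{et}(Z^{\ad},\OO^+\otimes\Lambda)$$
is an almost isomorphism. It is functorial in $Z$.
\end{thm}

With coefficients $\FF_p$ and $\OO^+/p$ this is \cite[Thm. 3.17]{Sc2}, combined with the comparison of algebraic and adic \'etale cohomology \cite[Thm. 3.7.2]{Hu}. The five lemma gives the statement modulo $p^n$, because $\OO_C$ and $\OO^+$ are flat over $\ZZ_p$. We then take the colimit over $n$.

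\subsection{Reminders on the Hodge--Tate complex}

Let $\cX$ be a smooth model, and let $\nu$ be the projection from the pro-\'etale site of $X^{\ad}$ to the Zariski site of $\fX$. We put
$$\cK=R\nu_*\widehat{\OO}^+,\qquad f=\zeta_p-1,\qquad \tO=L\eta_f\cK,$$
so that $v(f)=1/(p-1)$. By \cite[Cor. 3.17, Lem. 4.2]{Sc1} we have
$$H^j(\fX,\cK/p^n)\simeq H^j_{et}(X^{\ad},\OO^+/p^n).$$
We trivialize the Breuil--Kisin twist of $\OO_C$ once and for all, and omit it from the notation.

\begin{thm}[Bhatt--Morrow--Scholze]\label{tBMS}
\leavevmode
\begin{enumerate}
\item The complex $\tO$ is a commutative algebra in $D(\OO_{\fX})$, concentrated in non-negative degrees, and its algebra of cohomology sheaves is the exterior algebra $\bigoplus_a\Omega^a$.
\item There is an isomorphism $\tau_{\leq 1}\tO\simeq\widehat{\LL}_{\fX/\ZZ_p}[-1]$. Under it, the projection to $\mathcal{H}^1$ corresponds to the natural morphism $\widehat{\LL}_{\fX/\ZZ_p}\to\Omega^1$.
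\item For every $j\geq 0$ there are morphisms $\alpha:\tau_{\leq j}\tO\to\tau_{\leq j}\cK$ and $\beta:\tau_{\leq j}\cK\to\tau_{\leq j}\tO$ in $D(\OO_{\fX})$ with $\beta\circ\alpha=f^j$.
\end{enumerate}
\end{thm}

For $(1)$ and $(2)$ we refer to \cite[Thm. 8.3, Cor. 8.13, Prop. 8.15]{BMS}. Part $(3)$ is \cite[Cor. 6.5, Lem. 6.9]{BMS}, which applies because $\mathcal{H}^0(\cK)$ has no $f$-torsion.

\begin{lem}\label{l1}
The kernel of the morphism induced by $\alpha$
$$H^j(\fX,(\tau_{\leq j}\tO)\otimes\Lambda)\longrightarrow H^j_{et}(X^{\ad},\OO^+\otimes\Lambda)$$
is killed by $f^j$.
\end{lem}

\textit{Proof.} The complex $(\tau_{>j}\cK)/p^n$ lies in degrees $\geq j$, so its hypercohomology in degree $j-1$ is zero. Hence
$$H^j(\fX,(\tau_{\leq j}\cK)\otimes\Lambda)\longrightarrow H^j(\fX,\cK\otimes\Lambda)$$
is injective. A class in the kernel considered in the lemma is therefore killed by $\alpha$, and thus by $\beta\circ\alpha=f^j$. \hfill $\Box$ \\

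\subsection{Splitting the Hodge--Tate complex}

\begin{prop}\label{p1}
For every $a\geq 0$ there is a morphism $s_a:\Omega^a[-a]\to\tau_{\leq a}\tO$ in $D(\OO_{\fX})$ which induces multiplication by $a!\,\delta^a$ on $\mathcal{H}^a$.
\end{prop}

\textit{Proof.} For $a=0$ we take the unit. Since $\OO_K$ is defined over $W$ by an Eisenstein polynomial, we have $\LL_{\OO_K/W}\simeq\OO_K/\delta$. The transitivity triangle of $\cX$ is therefore
$$\OO_{\cX}/\delta\longrightarrow\LL_{\cX/W}\longrightarrow\Omega^1.$$
Its class lies in $\mathrm{Ext}^1(\Omega^1,\OO_{\cX}/\delta)$, and this group is killed by $\delta$. So multiplication by $\delta$ on $\Omega^1$ lifts to a morphism $\Omega^1\to\LL_{\cX/W}$. We pull this morphism back to $\fX$ and compose it with the natural morphism to $\widehat{\LL}_{\fX/W}$. As $k$ is perfect, $\widehat{\LL}_{W/\ZZ_p}=0$, and thus $\widehat{\LL}_{\fX/W}\simeq\widehat{\LL}_{\fX/\ZZ_p}$. By Theorem \ref{tBMS} $(2)$ we have obtained $s_1$.

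For $a>1$ we proceed as in \cite{DI}, and consider the composite
$$\Omega^a[-a]\longrightarrow(\Omega^1[-1])^{\otimes a}\xrightarrow{\ s_1^{\otimes a}\ }\tO^{\otimes a}\longrightarrow\tO.$$
The first arrow sends $\omega_1\wedge\dots\wedge\omega_a$ to $\sum_\sigma\mathrm{sgn}(\sigma)\,\omega_{\sigma(1)}\otimes\dots\otimes\omega_{\sigma(a)}$, and the last one is the product. The composite factors through $\tau_{\leq a}\tO$ for degree reasons. By Theorem \ref{tBMS} $(1)$ it induces $\pm a!\,\delta^a$ on $\mathcal{H}^a$, and we adjust the sign. \hfill $\Box$ \\

\begin{cor}\label{c1}
If $\OO_K=W$ and $j<p$, then $\tau_{\leq j}\tO\simeq\bigoplus_{a=0}^j\Omega^a[-a]$.
\end{cor}

\textit{Proof.} The elements $a!\,\delta^a$ are units for $a\leq j$, so the sum of the $s_a$ is a quasi-isomorphism. \hfill $\Box$ \\

\section{The filtration by dimension}

In this section $X$ is a projective variety over an algebraically closed field of characteristic zero.

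\begin{df}\label{d1}
For $d,j\geq 0$ we define
$$F^dH^j(X):=\bigcap_{Z}\ker\left(H^j_{et}(X,\Lambda)\to H^j_{et}(Z,\Lambda)\right),$$
where $Z$ runs over the closed subschemes of $X$ of dimension less than $d$.
\end{df}

We will use three properties of these groups. \\

\textbf{One subscheme is enough.} The group $H^j_{et}(X,\Lambda)$ is $p$-primary, and its $p$-torsion is finite, being a quotient of $H^j_{et}(X,\FF_p)$. So it satisfies the descending chain condition. The subschemes $Z$ in the definition are stable under finite unions. Consequently there is a single $Z$ of dimension less than $d$ such that $F^dH^j(X)$ is the kernel of restriction to $Z$. \\

\textbf{Extension of the base field.} Let $X'$ be obtained from $X$ by an extension of algebraically closed fields. The \'etale cohomology of $X$ and of its closed subschemes does not change under this extension. Hence $F^dH^j(X')\subset F^dH^j(X)$. \\

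\textbf{Relation to homology.} Assume that the base field is $\CC$. Let $N_dH_j(X)$ be the subgroup of $H_j(X(\CC),\ZZ)$ generated by the images of the groups $H_j(Z(\CC),\ZZ)$ with $\dim Z<d$. As $\Lambda$ is divisible, the comparison with singular cohomology gives $H^j_{et}(Z,\Lambda)\simeq\mathrm{Hom}(H_j(Z(\CC),\ZZ),\Lambda)$ for every $Z$, and therefore
\begin{equation}\label{e3}
F^dH^j(X)\simeq\mathrm{Hom}\left(H_j(X(\CC),\ZZ)/N_dH_j(X),\Lambda\right).
\end{equation}

We now turn to rationally connected varieties. For a complex projective variety $X$, let $\mathcal{Z}_1(X)$ be the topological group of its algebraic one-cycles. For $j\geq 2$, the Lawson homology group $L_1H_j(X):=\pi_{j-2}\mathcal{Z}_1(X)$ comes with a cycle map
$$\Phi_j:L_1H_j(X)\longrightarrow H_j(X(\CC),\ZZ).$$

\begin{thm}[Hu--Wu]\label{tHW}
If $X$ is a smooth projective rationally connected complex variety, then $\Phi_j$ is surjective for all $j\geq 2$.
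\end{thm}

This is proved for $j\leq 4$ in \cite[Thm. 3.2]{HW1}, and in general it is contained in \cite[Thm. 1.1]{HW2}. For earlier results on $H_3$ modulo torsion, see \cite{Vo}.

\begin{prop}\label{p2}
Let $X$ be a smooth projective rationally connected variety over $C$. Then $F^jH^j(X)=0$ for all $j\geq 1$.
\end{prop}

\textit{Proof.} The variety $X$ is defined over a countable subfield of $C$. The field $C$ is algebraically closed and contains $\QQ_p$, so this subfield lies in a subfield of $C$ isomorphic to $\CC$. By the second property above we may assume that $X$ is a complex variety. By \eqref{e3}, it is then enough to show that $N_jH_j(X)$ is the whole of $H_j(X(\CC),\ZZ)$.

For $j=1$ this holds because $X(\CC)$ is simply connected \cite[Cor. 4.18]{De}. For $j\geq 2$ it follows from Theorem \ref{tHW}, because the image of $\Phi_j$ is contained in $N_jH_j(X)$. This inclusion is the comparison between the topological and geometric filtrations of Friedlander and Mazur \cite[Ch. 4 and 7]{FM}, and we recall why it holds with integral coefficients. The image of $\Phi_j$ is generated by the classes swept out by families of one-cycles over classes in $H_{j-2}(B(\CC),\ZZ)$, where $B$ is a projective variety, possibly singular. If $\dim B>j-2$, we choose an ample divisor $B'\subset B$ with smooth complement. This complement is affine, so its Borel--Moore homology vanishes below its dimension, and $H_{j-2}(B'(\CC),\ZZ)$ surjects onto $H_{j-2}(B(\CC),\ZZ)$. By induction we may assume that $\dim B\leq j-2$. The family then sweeps out a closed subset of dimension at most $j-1$. \hfill $\Box$ \\

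\section{Torsion in coherent cohomology}

We return to a smooth model $\cX$, with generic fiber $X$ over $C$.

\subsection{Restriction to small subvarieties}

\begin{prop}\label{p3}
Let $\cE$ be a vector bundle on $\fX$, and let $s:\cE[-a]\to\cK$ be a morphism in $D(\OO_{\fX})$. Let $Z\subset X$ be a closed subscheme of dimension less than $b$. Then the composite
$$H^b(\fX,\cE\otimes\Lambda)\xrightarrow{\ s\ }H^{a+b}_{et}(X^{\ad},\OO^+\otimes\Lambda)\longrightarrow H^{a+b}_{et}(Z^{\ad},\OO^+\otimes\Lambda)$$
is zero.
\end{prop}

\textit{Proof.} The components of the Hilbert scheme of $\cX$ are proper, so $Z$ extends to a closed subscheme of $\cX_{\OO_C}$ which is flat and of finite presentation over $\OO_C$. Its special fiber has the same dimension as $Z$. Let $\iota:T\hookrightarrow\fX$ be the underlying closed subset of this special fiber.

The specialization map of $X^{\ad}$ sends $Z^{\ad}$ into $T$. We thus have a projection $\nu_Z$ from the \'etale site of $Z^{\ad}$ to $T$, and restriction to $Z$ is induced by a morphism of complexes of abelian sheaves
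$$\cK/p^n\longrightarrow\iota_*R\nu_{Z*}(\OO^+/p^n).$$
By adjunction, the composite of $s/p^n$ with this morphism factors through $\iota_*\iota^{-1}(\cE/p^n)[-a]$. Therefore, modulo $p^n$, the composite in the statement factors through $H^b(T,\iota^{-1}(\cE/p^n))$. Here $\cE/p^n$ is a sheaf placed in degree $0$, and $T$ is a noetherian space of dimension less than $b$. This group is zero by Grothendieck's vanishing theorem, and we conclude by taking the colimit over $n$. \hfill $\Box$ \\

Given $d$ and $j$, we choose $Z\subset X$ of dimension less than $d$ such that $F^dH^j(X)$ is the kernel of restriction to $Z$. We set
$$B^{d,j}:=\ker\left(H^j_{et}(X^{\ad},\OO^+\otimes\Lambda)\to H^j_{et}(Z^{\ad},\OO^+\otimes\Lambda)\right).$$
We apply Theorem \ref{tS} to $X$ and to $Z$. As $\OO_C$ is flat over $\ZZ_p$, we get an almost isomorphism
\begin{equation}\label{e4}
F^dH^j(X)\otimes_{\ZZ_p}\OO_C\longrightarrow B^{d,j}.
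\end{equation}

\subsection{The main inequality}

In the rest of this section $\OO_K=W$. Recall that $h^{a,b}=\dim_CH^b(X,\Omega^a)$ and $t^{a,b}=\dim_kH^b(\cX,\Omega^a)[p]$.

\begin{thm}\label{t1}
Let $\cX$ be a smooth model over $W$. For $1\leq d\leq j\leq p-2$ we have
$$\sum_{b=d}^{j}\left(h^{j-b,b}+t^{j-b,b+1}\right)\leq\dim_{\FF_p}F^dH^j(X)[p].$$
\end{thm}

\textit{Proof.} Let $r$ be the left hand side and $r'$ the right hand side. We consider the $W$-module
$$M:=\bigoplus_{b=d}^jH^b(\cX,\Omega^{j-b}\otimes\Lambda).$$
The first term of \eqref{e1} is $p$-divisible, so that sequence remains exact on $p$-torsion. This shows that $\dim_kM[p]=r$.

By Corollary \ref{c1} and \eqref{e2}, the module $M\otimes_W\OO_C$ is a direct summand of $H^j(\fX,(\tau_{\leq j}\tO)\otimes\Lambda)$. By Lemma \ref{l1} it maps to $H^j_{et}(X^{\ad},\OO^+\otimes\Lambda)$ with a kernel killed by $f^j$. By Proposition \ref{p3} its image lies in $B^{d,j}$, since $b\geq d$ for every summand of $M$. On $p$-torsion we get a morphism
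$$u:(\OO_C/p)^r\longrightarrow B^{d,j}[p]$$
whose kernel is killed by $f^j$. From \eqref{e4} we also get an almost isomorphism
$$w:(\OO_C/p)^{r'}\longrightarrow B^{d,j}[p].$$

We have $v(f^j)=j/(p-1)<1$, so we can choose $\epsilon\in\fm$ with $v(\epsilon^2f^j)<1$. For $y\in B^{d,j}[p]$ we choose $x$ with $w(x)=\epsilon y$ and put $g(y)=\epsilon x$. As $\epsilon$ kills the kernel of $w$, this defines an $\OO_C$-linear map $g$. It satisfies $w\circ g=\epsilon^2$. The kernel of
$$g\circ u:(\OO_C/p)^r\longrightarrow(\OO_C/p)^{r'}$$
is therefore killed by $\epsilon^2f^j$.

Suppose that $r>r'$. We lift $g\circ u$ to a matrix over $\OO_C$. This matrix kills a non-zero vector, which we may rescale so that its coordinates are in $\OO_C$ and one of them is a unit. The reduction of this vector modulo $p$ lies in the kernel of $g\circ u$, and its annihilator is $p\OO_C$. This contradicts $v(\epsilon^2f^j)<1$. \hfill $\Box$ \\

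\subsection{Rationally connected varieties}

\begin{thm}\label{t2}
Let $\cX$ be a smooth model over $W$ such that $X$ is rationally connected. Then $H^i(\cX,\OO_{\cX})=0$ for $0<i<p$.
\end{thm}

\textit{Proof.} For $i>0$ we have $H^i(X,\OO_X)=0$ by \cite[Cor. 4.18]{De}, so $H^i(\cX,\OO_{\cX})$ is a torsion module. It remains to show that $t^{0,i}=0$ for $0<i<p$.

The special fiber is smooth and geometrically connected, so $H^0(\cX_k,\OO)=k$. The reduction map on $H^0$ is thus surjective, and this gives $t^{0,1}=0$. For $2\leq i\leq p-1$ we apply Theorem \ref{t1} with $d=j=i-1$. The right hand side is zero by Proposition \ref{p2}, and so $t^{0,i}=0$. \hfill $\Box$ \\

\begin{cor}\label{c2}
Let $\cX$ be a smooth projective $W$-scheme with geometrically connected fibers of dimension $n$. Assume that its geometric generic fiber is rationally connected, or that its geometric special fiber is separably rationally connected.
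\begin{enumerate}
\item We have $H^i(\cX_k,\OO)=0$ for $0<i<p-1$.
\item If $n<p$, then $H^i(\cX_k,\OO)=0$ for all $i>0$.
\item If $n=p$ and $\cX_{\bar k}$ is separably rationally connected, then again $H^i(\cX_k,\OO)=0$ for all $i>0$.
\end{enumerate}
\end{cor}

\textit{Proof.} Separable rational connectedness is open in smooth proper families \cite[IV.3.11]{Ko}, so $X$ is rationally connected under either assumption. We use the exact sequences
$$0\to H^i(\cX,\OO)/p\to H^i(\cX_k,\OO)\to H^{i+1}(\cX,\OO)[p]\to 0.$$
Parts $(1)$ and $(2)$ follow from Theorem \ref{t2} and from the vanishing of $H^i(\cX,\OO)$ for $i>n$.

In case $(3)$ we have $H^0(\cX_k,\Omega^n)=0$ by \cite[IV.3.8]{Ko}, hence $H^n(\cX_k,\OO)=0$ by Serre duality. Nakayama's lemma then gives $H^n(\cX,\OO)=0$. Together with Theorem \ref{t2}, this shows that $H^i(\cX,\OO)=0$ for all $i>0$. \hfill $\Box$ \\

\begin{rmk}
\emph{In cases $(2)$ and $(3)$, d\'evissage and the Artin--Schreier sequence give $H^i(\cX_k,W_m\OO)=0$ and $H^i_{et}(\cX_{\bar k},\ZZ/p^m)=0$ for all $i,m>0$. For these varieties, the vanishing theorems of \cite{Es,BER} thus hold without inverting $p$.}
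\end{rmk}

\section{Partial extension to large degrees and ramified bases}

We now allow $K$ and the degree to be arbitrary. Corollary \ref{c1} no longer applies, but Proposition \ref{p1} still measures how far the Hodge--Tate complex is from being split. For $j\geq 0$ we put
$$\gamma_j:=\prod_{a=1}^j a!\,\delta^a,\qquad c_j:=v(f^j\gamma_j)=\frac{j}{p-1}+\sum_{a=1}^jv(a!)+\frac{j(j+1)}{2}\,v(\delta).$$

\begin{lem}\label{l2}
There is a morphism $\rho_j:\tau_{\leq j}\tO\to\OO_{\fX}$ in $D(\OO_{\fX})$ whose restriction to $\tau_{\leq 0}\tO=\OO_{\fX}$ is multiplication by $\gamma_j$.
\end{lem}

\textit{Proof.} We take $\rho_0=\mathrm{id}$. For $j\geq 1$ we consider the triangle
$$\tau_{\leq j-1}\tO\longrightarrow\tau_{\leq j}\tO\longrightarrow\Omega^j[-j]\xrightarrow{\ \partial\ }(\tau_{\leq j-1}\tO)[1].$$
By Proposition \ref{p1}, multiplication by $j!\,\delta^j$ on $\Omega^j[-j]$ lifts to $\tau_{\leq j}\tO$. So $j!\,\delta^j\partial=0$. The obstruction to extending $j!\,\delta^j\rho_{j-1}$ to $\tau_{\leq j}\tO$ is $\rho_{j-1}[1]\circ j!\,\delta^j\partial$, which is zero. We let $\rho_j$ be such an extension. \hfill $\Box$ \\

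\begin{thm}\label{t3}
Let $\cX$ be a smooth model over $\OO_K$ such that $X$ is rationally connected. For every $i>0$, the annihilator of $H^i(\cX,\OO_{\cX})$ is generated by an element of valuation at most $c_{i-1}$.
\end{thm}

\textit{Proof.} As in the proof of Theorem \ref{t2}, the modules $H^i(\cX,\OO)$ are torsion for $i>0$, and $H^1(\cX,\OO)=0$. Let $j=i-1\geq 1$ and $M=H^j(\cX,\OO\otimes\Lambda)$. By \eqref{e1} we have $M\simeq H^i(\cX,\OO)$. Using \eqref{e2}, we consider the composite
$$M\otimes_{\OO_K}\OO_C\longrightarrow H^j(\fX,(\tau_{\leq j}\tO)\otimes\Lambda)\longrightarrow H^j_{et}(X^{\ad},\OO^+\otimes\Lambda).$$
Its kernel is killed by $f^j\gamma_j$, by Lemmas \ref{l2} and \ref{l1}. Its image lies in $B^{j,j}$ by Proposition \ref{p3}, and $\fm$ kills $B^{j,j}$ by \eqref{e4} and Proposition \ref{p2}. Therefore $f^j\gamma_j\fm$ kills $M\otimes_{\OO_K}\OO_C$.

If $z\in\OO_K$ generates the annihilator of $M$, then $\OO_C/z$ embeds in $M\otimes_{\OO_K}\OO_C$. It follows that $v(z)\leq c_j+v(\epsilon)$ for all $\epsilon\in\fm$, and so $v(z)\leq c_j$. \hfill $\Box$ \\

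Over a localization of $\ZZ$ the different is trivial at every prime, and the bounds at the various primes can be gathered into a single integer.

\begin{cor}
For $i>0$ let
$$e_i:=\prod_{\ell\ \mathrm{prime}}\ell^{\lfloor(i-1)/(\ell-1)\rfloor}\cdot\prod_{a=1}^{i-1}a!,$$
an integer whose prime factors are at most $i$. For every $m\geq 1$ and every smooth projective $\ZZ[1/m]$-scheme $\cX$ with rationally connected geometric generic fiber, $H^i(\cX,\OO_{\cX})$ is killed by $e_i$.
\end{cor}

\textit{Proof.} The group $H^i(\cX,\OO_{\cX})$ is finite, of order prime to $m$. For $p\nmid m$ its $p$-primary part is $H^i(\cX_{\ZZ_p},\OO)$. By Theorem \ref{t3} this part is killed by $p^{\lfloor c_{i-1}\rfloor}$, and $\lfloor c_{i-1}\rfloor$ is the $p$-adic valuation of $e_i$. \hfill $\Box$ \\

\end{document}
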